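\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{im}

\title{Thick models of real algebraic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

Let $M$ be a compact Nash submanifold of $\R^n$, that is, a compact $C^\infty$ submanifold without boundary which is a semialgebraic set. The main example is a compact nonsingular real algebraic set. We compare two measures of how complicated the isotopy class of $M$ is, one algebraic and one metric.

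A semialgebraic set has \emph{complexity at most $D$}, $D\ge 2$, if it is a Boolean combination of at most $D$ sets $\{P>0\}$ with $\deg P\le D$. The coefficients are arbitrary real numbers. Thus the common zero set of any family of polynomials of degree at most $D$ has complexity at most $2D$. The \emph{reach} of $M$ is the supremum of those $t$ for which every point at distance less than $t$ from $M$ has a unique nearest point in $M$. We identify $\RP^n$ with the set of orthogonal projections of $\R^{n+1}$ of rank one, so that both notions apply to its submanifolds. Isotopies are ambient and of class $C^\infty$ unless we say otherwise.

\begin{thm}\label{reach}
There is $c=c(n)$ such that every compact Nash submanifold $M\subset \R^n$ of complexity at most $D$ is isotopic to a submanifold of the unit ball of reach at least $D^{-c}$. Every compact Nash submanifold of $\RP^n$ of complexity at most $D$ is isotopic in $\RP^n$ to a submanifold of reach at least $D^{-c}$.
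\end{thm}

The reach of $M$ itself has no lower bound in terms of $D$. For the isotopy class, a power of $D$ is the best one can expect. Indeed, if $p$ is a polynomial of degree $d$ with $d$ simple real roots and $\eps>0$ is small, then $\{\sum_i p(x_i)^2=\eps\}$ has $d^n$ components, so any model of it in the unit ball has reach $O(1/d)$. We do not determine the optimal exponent.

Theorem \ref{reach} is a converse to the quantitative form of the Seifert--Nash approximation theorem. Lerario and Stecconi \cite{LS} showed that a compact hypersurface of the unit ball of reach $\tau\le 1$ is isotopic to the zero set, in a fixed ball, of a polynomial of degree $O(\tau^{-2})$. Hence, on isotopy classes of hypersurfaces, the least complexity and the inverse of the greatest reach are polynomially equivalent. For the role of such invariants in the topology of spaces of hypersurfaces see \cite{nabutovsky}. For curves in $\R^3$, Theorem \ref{reach} follows from the bounds on ropelength by crossing number, cf. \cite{CFM}. In arbitrary dimension the only approach we know of is to choose good coefficients by effective real algebraic geometry and to estimate the reach by their height, cf. \cite{BPR}, \cite{LT}. As there are about $D^n$ coefficients, this gives bounds that are doubly exponential in a power of $D$.

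The intrinsic counterpart of Theorem \ref{reach} is the following.

\begin{thm}\label{metric}
A compact Nash submanifold of $\R^n$ or of $\RP^n$, of complexity at most $D$, carries a Riemannian metric with sectional curvatures in $[-1,1]$, injectivity radius at least $1$, and volume at most $D^{c(n)}$.
\end{thm}

In particular its minimal volume \cite{gromov1982} is polynomially bounded in $D$. It is classical that $M$ has a triangulation with $D^{c(n)}$ simplices \cite{BPR}. This does not give Theorem \ref{metric}, since it controls neither the number of simplices at a vertex nor the smooth structure.

For complete intersections the equations themselves can be made well conditioned. If $L$ is a linear map with values in $\R^k$, put $\mu(L)=\min_{|\xi|=1}|L^*\xi|$. Let $I=[0,1]$.

\begin{thm}\label{condition}
Let $f:\R^n\to\R^k$ be a polynomial map of degree at most $D$ such that $0$ is a regular value and $M=f^{-1}(0)$ is compact. There are $c=c(n)$ and a polynomial map $g:\R^n\to\R^k$ of degree at most $D^c$ such that
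\begin{enumerate}
\item $|g|\le 1$ and $|g|+\mu(dg)\ge D^{-c}$ on $I^n$;
\item $g^{-1}(0)\cap I^n$ lies in the interior of $I^n$ and is isotopic to $M$.
\end{enumerate}
\end{thm}

Gayet and Welschinger \cite{GW} proved that every compact hypersurface occurs with positive frequency in random real algebraic hypersurfaces. Their constant depends on the transversality of a defining polynomial. For the local limit of their model we get a bound in terms of the degree alone.

\begin{thm}\label{random}
Let $M$ be as in Theorem \ref{condition}, with $k=1$, and let $\Phi$ be the centered Gaussian field on $\R^n$ with covariance $e^{-|x-y|^2/2}$. There are $c=c(n)$ and $L\le D^c$ such that, with probability at least $\exp(-D^c)$, the zero set of $\Phi$ in $[0,L]^n$ is isotopic to $M$.
\end{thm}

The proofs use the cylindrical decomposition, Yomdin's quantitative Sard theorem \cite{yomdin1983}, and the reparametrization theorem stated below. The use of Yomdin's theorem to obtain transversality with estimates goes back to Donaldson \cite{donaldson}. We write $\|f\|_r$ for the supremum of the derivatives of order at most $r$, computed in a fixed finite atlas in the case of a sphere or of $\RP^n$. The complexity of a map is that of its graph.

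\begin{thm}\label{repar}
Let $W$ be $I^n$ or $\RP^n$, let $r\ge1$, and let $\F$ be a family of at most $D$ semialgebraic functions $W\to[-1,1]$ of class $C^{(n+1)r}$ and of complexity at most $D$. There are $c=c(n,r)$ and a semialgebraic $C^r$ diffeomorphism $h$ of $W$, $C^r$-isotopic to the identity and of complexity at most $D^c$, such that $\|f\circ h\|_r\le D^c$ for all $f\in\F$.
\end{thm}

This is a version of the algebraic lemma of Yomdin and Gromov \cite{yomdin1987}, \cite{gromov1987}. The polynomial bounds of \cite{BN} and \cite{NZ} for that lemma concern charts that need not fit together, and so do not produce an isotopy. The one-variable estimate in Subsection \ref{vertical}, and the idea of testing derivatives along sections on which they are largest, are taken from \cite{yomdin1987}, \cite{gromov1987}. Bands that may pinch, and finite families of sections that detect a maximum, appear as capsules and detectors in Paw\l ucki's construction of $C^p$ triangulations \cite{pawlucki}.

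\section{Proofs}

\subsection{Cylindrical decomposition}\label{cylindrical}
We call a number \emph{controlled} if it is at most $D^c$, where $c$ depends only on the dimensions and on the orders of differentiability. A semialgebraic set or map is controlled if its complexity is. A finite family is controlled if its cardinality and all its members are. The constants in $O(\cdot)$ depend on the same data as $c$.

We need the following facts, see \cite{BPR}, Chapters 5, 11 and 14.
\begin{enumerate}
\item[(a)] A controlled family of subsets of $\R^m$ admits a compatible cylindrical decomposition whose cells form a controlled family. The cells, and the functions bounding them, are Nash.
\item[(b)] Boolean combinations of a controlled family are controlled. So is a set defined from controlled sets by a first order formula of bounded length.
\end{enumerate}
Thus closures, compositions, inverses and derivatives of bounded order of controlled objects are controlled. A controlled function is Nash on the cells of a controlled decomposition. A controlled surjection has a controlled section, obtained by taking midpoints in cells.

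Complexity does not depend on the real constants occurring in a formula. In particular, the small numbers $\eps$ and $\delta$ chosen below may depend on the data in an arbitrary way.

Let $S\subset\R^m$ be a bounded cell of dimension $d$. A coordinate projection $p$ maps $S$ diffeomorphically onto an open cell of $\R^d$. We put $\Omega_S=p^{-1}(p(S))$ and let $\rho_S:\Omega_S\to S$ be the Nash retraction along the fibers of $p$. We denote by $\tau_S:S\to(0,1)^d$ the Nash diffeomorphism obtained by rescaling the successive fibers affinely. These maps are controlled if $S$ is.

\subsection{Cut-off functions}
In this subsection and the next two, $B=I^m$. The following lemma allows us to extend a choice made separately over each cell, provided the condition it has to satisfy is open.

\begin{lem}\label{cutoff}
Let $\mathcal E$ be a controlled cylindrical decomposition of $B$. There is a controlled family of cells $S_1,\dots,S_N$, each contained in a cell of $\mathcal E$, with the following property. For any open subsets $U_i$ of $B$ with $S_i\subset U_i\subset\Omega_{S_i}$, there are controlled $C^q$ functions $\chi_i:B\to I$ such that
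\begin{enumerate}
\item $\supp\chi_i\subset U_i$;
\item no point lies in more than $m+1$ of the supports;
\item at every point of $B$ one of the $\chi_i$ equals $1$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $Y_m=B$. Given a closed set $Y_d$ of dimension at most $d$, take a decomposition refining $\mathcal E$ and compatible with $Y_d$. Let $\mathcal S_d$ be the set of its $d$-dimensional cells contained in $Y_d$. Let $Y_{d-1}$ be the closure of the union of the remaining cells of $Y_d$ and of the sets $\overline S\setminus S$, $S\in\mathcal S_d$. Then $\dim Y_{d-1}<d$. The cells $S_i$ are the members of $\mathcal S_0,\dots,\mathcal S_m$.

Suppose that the functions corresponding to $\mathcal S_0,\dots,\mathcal S_{d-1}$ have been constructed, and that the interiors of the sets where they equal $1$ cover $Y_{d-1}$. Let $U$ be the union of these interiors. For $S\in\mathcal S_d$ the set $S\setminus U=\overline S\setminus U$ is compact. Hence $\tau_S(S\setminus U)\subset(2\delta,1-2\delta)^d$ for some $\delta>0$.

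Let $\beta_1,\beta_2:\R\to I$ be piecewise polynomial $C^q$ functions of bounded complexity. We require that $\beta_1$ be supported in $[\delta,1-\delta]$ and equal to $1$ on $[2\delta,1-2\delta]$, and that $\beta_2$ be supported in $[-1,1]$ and equal to $1$ near $0$. Define
$$
\chi_S(x)=\beta_2\bigl(\eps^{-2}|x-\rho_S(x)|^2\bigr)\prod_{j=1}^d\beta_1\bigl((\tau_S)_j(\rho_S(x))\bigr)
$$
on $\Omega_S$, and $\chi_S=0$ elsewhere. This function equals $1$ near $S\setminus U$. Its support is a compact subset of $\Omega_S$, contained in the closed $\eps$-neighborhood of $\tau_S^{-1}([\delta,1-\delta]^d)$. For $S\in\mathcal S_d$ the latter compact sets are pairwise disjoint. So for small $\eps$ the supports are pairwise disjoint and satisfy (1). Now $Y_d$ is covered in the same way as $Y_{d-1}$ was, and the lemma follows by induction on $d$.
\end{proof}

\subsection{Vertical derivatives}\label{vertical}
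We denote the points of $B\times I$ by $(x,y)$ or by $(x,s)$.

\begin{prop}\label{vert}
Let $q>r$ and let $\F$ be a controlled family of $C^q$ functions $B\times I\to[-1,1]$. There is a controlled $C^q$ function $\psi:B\times I\to I$, nondecreasing in $s$, equal to $0$ for $s\le 1/3$ and to $1$ for $s\ge 2/3$, such that the derivatives
\begin{equation}\label{vertder}
\partial_s^j\bigl[f(x,\psi(x,s))\bigr],\qquad f\in\F,\quad j\le r,
\end{equation}
are bounded by a controlled number.
\end{prop}

\begin{proof}
We may suppose that the coordinate $y$ belongs to $\F$. Let $\omega$ be the polynomial with $\omega(0)=0$ and $\omega(1)=1$ whose derivative is a multiple of $s^q(1-s)^q$. If $\varphi_1,\dots,\varphi_N$ are $C^q$ functions of $(x,t)$, $t\in I$, with $\varphi_i(x,1)=\varphi_{i+1}(x,0)$, we define their \emph{concatenation} by
$$
\varphi\Bigl(x,\frac{i-1+s}{N}\Bigr)=\varphi_i(x,\omega(s)),\qquad s\in I .
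$$
It is of class $C^q$, because the derivatives of $\omega$ of orders $1,\dots,q$ vanish at $0$ and at $1$.

\emph{Step 1: construction over a cell.} For $v\in\F$ let $Z_v$ be the closed set where $|\partial_yf|\le|\partial_yv|$ for all $f\in\F$. These sets cover $B\times I$, and $|\partial_yv|\ge1$ on $Z_v$. Where $\partial_yv\ne0$ put $\partial_v=(\partial_yv)^{-1}\partial_y$. Take a controlled cylindrical decomposition of $B\times I$ compatible with the sets $Z_v$ and with the signs of all $\partial_v^lf$, $l\le r+1$. Let $\mathcal E$ be the induced decomposition of $B$.

Fix $E\in\mathcal E$ and let $0=y_0<\dots<y_N=1$ be the Nash functions bounding the cells over $E$. The band between $y_{i-1}$ and $y_i$ lies in some $Z_v$. Define $\varphi_i(x,t)\in[y_{i-1}(x),y_i(x)]$ by
$$
v(x,\varphi_i(x,t))=(1-t)\,v(x,y_{i-1}(x))+t\,v(x,y_i(x)).
$$
Since $|\partial_yv|\ge1$ on the closed band, $\varphi_i$ is of class $C^q$ on $E\times I$ and increasing in $t$.

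Fix $x\in E$ and $f\in\F$, and let $u(t)=f(x,\varphi_i(x,t))$. Then $|u'|\le2$, and none of the derivatives $u^{(l)}$, $l\le r+1$, changes sign. Write $d(t)=\min(t,1-t)$. For $l<r$ the function $u^{(l+1)}$ is monotone. Its value at $t$ therefore lies between the left and right difference quotients of $u^{(l)}$ with step $d(t)/2$, and
$$
|u^{(l+1)}(t)|\le\frac4{d(t)}\,\sup_{|t'-t|\le d(t)/2}|u^{(l)}(t')| .
$$
By induction, $u^{(l)}(t)=O(d(t)^{1-l})$ for $1\le l\le r$. Now $d(\omega(s))$ is comparable to $d(s)^{q+1}$, and $\omega^{(a)}(s)=O(d(s)^{q+1-a})$ for $a\le r$. For $1\le j\le r$, every term of $(u\circ\omega)^{(j)}$ has the form
$$
u^{(l)}(\omega)\,\omega^{(a_1)}\cdots\omega^{(a_l)},\qquad a_1+\dots+a_l=j,
$$
and is thus $O(d(s)^{q+1-j})=O(1)$.

Let $\psi_E$ be the concatenation of $\varphi_1,\dots,\varphi_N$. It is controlled, of class $C^q$ on $E\times I$, and increases from $0$ to $1$. The derivatives \eqref{vertder} formed with $\psi_E$ are $O(N^r)$. Fix a controlled number $A$ which bounds them strictly for all $E$.

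\emph{Step 2: gluing.} Let $S_1,\dots,S_N$ now be the cells of Lemma \ref{cutoff}. If $S_i\subset E$, put
$$
\psi_i(x,s)=\psi_E(\rho_{S_i}(x),s),\qquad x\in B\cap\Omega_{S_i}.
$$
Let $U_i$ be the set of $x$ at which the derivatives \eqref{vertder} formed with $\psi_i$ are less than $A$ in absolute value for all $s\in I$. It is open and contains $S_i$. Take the corresponding functions $\chi_i$. Replace $\psi_i$ by $(1-\eps)\psi_i+\eps s$, with $\eps$ so small that the bound $A$ still holds over the compact set $\supp\chi_i$. Then every $\psi_i(x,\cdot)$ is a diffeomorphism of $I$.

Put $c_i=1-\prod_{j\le i}(1-\chi_j)$. Then $0=c_0\le c_1\le\dots\le c_N=1$, and $c_i=c_{i-1}$ outside $\supp\chi_i$. The $c_i$ are controlled, because at any point at most $m+1$ factors differ from $1$. Define $a_i(x)$ and $b_i(x)$ by $\psi_i(x,a_i)=c_{i-1}(x)$ and $\psi_i(x,b_i)=c_i(x)$, and let
$$
\tilde\varphi_i(x,t)=\psi_i\bigl(x,(1-t)a_i(x)+t\,b_i(x)\bigr).
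$$
Outside $\supp\chi_i$ this equals $c_i(x)$. So it extends by $c_i$ to a $C^q$ function on $B\times I$, which is nondecreasing in $t$ and goes from $c_{i-1}$ to $c_i$. The derivatives of $f(x,\tilde\varphi_i(x,t))$ in $t$ of orders $1,\dots,r$ are at most $A$ over $\supp\chi_i$, since $0\le b_i-a_i\le1$, and they vanish elsewhere. We take for $\psi$ the concatenation of $N$ copies of the constant $0$, of $\tilde\varphi_1,\dots,\tilde\varphi_N$, and of $N$ copies of the constant $1$.
\end{proof}

By compactness, for every sufficiently small $\eps>0$ the function
\begin{equation}\label{phi}
\phi(x,s)=(1-\eps)\psi(x,s)+\eps s
\end{equation}
also satisfies a controlled bound for \eqref{vertder}. Neither this bound nor the complexity of $\phi$ depends on $\eps$. Moreover $\partial_s\phi>0$, $\phi=\eps s$ for $s\le1/3$, and $1-\phi=\eps(1-s)$ for $s\ge2/3$.

\subsection{Horizontal derivatives}
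Once the vertical derivatives are bounded, all the other derivatives are governed by finitely many functions on the base.

\begin{prop}\label{hor}
Let $q\ge2r$ and let $g:B\times I\to\R$ be a controlled $C^q$ function with $|\partial_s^jg|\le A$ for $0\le j\le r$, where $A\ge 1$ is controlled. There is a controlled family $\F'$ of $C^{q-r}$ functions $B\to[-1,1]$ with the following property. If $\gamma$ is a $C^r$ map from a cube to $B$ and $\|f'\circ\gamma\|_r$ is controlled for all $f'\in\F'$, then $G(u,s)=g(\gamma(u),s)$ has controlled $C^r$ norm.
\end{prop}

\begin{proof}
Let $J(x,s)\in\R^e$ be the vector of all partial derivatives of $g$ of order at most $r$. The number $e$ depends only on $m$ and $r$. For each $x$ there are $s_1,\dots,s_e\in I$ such that every $J(x,s)$, $s\in I$, belongs to
$$
K(x;s_1,\dots,s_e)=\Bigl\{\sum_a\lambda_aJ(x,s_a);\ |\lambda_a|\le1\Bigr\}.
$$
This is Auerbach's argument. Among the vectors $J(x,s)$ choose a basis of their linear span with the largest determinant in absolute value, apply Cramer's rule, and complete the list of the $s_a$ arbitrarily.

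The condition on $(x,s_1,\dots,s_e)$ is expressed by a formula of bounded length. Hence we may choose the $s_a$ as controlled functions of $x$, Nash on the cells of a controlled decomposition $\mathcal E$. Let $S_i$ be the cells of Lemma \ref{cutoff} and write $\rho_i=\rho_{S_i}$. Let $U_i$ be the set of $x\in B\cap\Omega_{S_i}$ such that
$$
\dist\bigl(J(x,s),\,K(x;s_1(\rho_i(x)),\dots,s_e(\rho_i(x)))\bigr)<1\quad\text{for all }s\in I .
$$
It is open and contains $S_i$. With the corresponding $\chi_i$ put $\sigma_{ia}=\chi_i\cdot(s_a\circ\rho_i)$, extended by zero. These are controlled $C^q$ functions $B\to I$. Given $x\in B$, choose $i$ with $\chi_i(x)=1$. Then for every $s\in I$
\begin{equation}\label{span}
J(x,s)=\sum_a\lambda_aJ(x,\sigma_{ia}(x))+R,\qquad|\lambda_a|\le1,\quad|R|\le1 .
\end{equation}
Let $\F'$ consist of the coordinates of $B$, the functions $\sigma=\sigma_{ia}$, and the functions $A^{-1}(\partial_s^jg)(x,\sigma(x))$, $j\le r$.

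Let $\gamma$ be as in the statement. Fix $\sigma=\sigma_{ia}$, put $\tilde\sigma=\sigma\circ\gamma$, and consider
$$
T(u,s)=\sum_{j\le r}\frac1{j!}\,(\partial_s^jg)(\gamma(u),\tilde\sigma(u))\,(s-\tilde\sigma(u))^j .
$$
By assumption $\|T\|_r$ is controlled. By Taylor's formula $|G-T|$ is bounded by a constant times $|s-\tilde\sigma(u)|^{r+1}$. So $G$ and $T$ have the same $r$-jet at each point of the graph of $\tilde\sigma$, and the $r$-jet of $G$ is controlled on this graph.

By the chain rule, the $r$-jet of $G$ at $(u,s)$ equals $\Lambda_uJ(\gamma(u),s)$, where $\Lambda_u$ is a linear map that does not depend on $s$. Its coefficients are polynomials in the derivatives of $\gamma$ at $u$, so its norm is controlled. Applying $\Lambda_u$ to \eqref{span} with $x=\gamma(u)$, we see that the $r$-jet of $G$ is controlled at every point.
\end{proof}

\subsection{Proof of Theorem \ref{repar} for the cube}
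Call a $C^r$ map $h=(h_1,\dots,h_n)$ of $I^n$ \emph{triangular} if each $h_j$ depends only on $x_1,\dots,x_j$, satisfies $\partial_jh_j>0$, and equals $x_j$ when $x_j\in\{0,1\}$. Triangular maps are diffeomorphisms of $I^n$. They form a convex set containing the identity, so they are isotopic to it.

We show by induction on $n$ that $h$ can be taken triangular, the case $n=0$ being trivial. Let $B=I^{n-1}$ and $q=(n+1)r$, and take $\phi$ as in \eqref{phi}. Apply Proposition \ref{hor} to each function $f(x,\phi(x,s))$, $f\in\F$, and let $\F'$ be the union of the resulting families. It is a controlled family of $C^{nr}$ functions on $B$. Let $\gamma$ be the triangular map given for $\F'$ by the inductive hypothesis. Then
$$
h(u,s)=\bigl(\gamma(u),\phi(\gamma(u),s)\bigr)
$$
is triangular and controlled, and $\|f\circ h\|_r$ is controlled for all $f\in\F$.

\subsection{Proof of Theorem \ref{repar} for the projective space}
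It suffices to prove the following statement on the sphere.

\emph{For a controlled family $\F$ of $C^{(n+1)r}$ functions $S^n\to[-1,1]$ there is a controlled $C^r$ isotopy $h_t$, $t\in I$, of odd diffeomorphisms of $S^n$, starting at the identity, such that $(t,x)\mapsto h_t(x)$ and all $f\circ h_1$ have controlled $C^r$ norms.}

This is trivial for $n=0$. Let $n\ge 1$ and $q=(n+1)r$. We may suppose that $\F$ contains $f(-x)$ together with $f(x)$. Fix a semialgebraic $C^q$ map $\kappa:S^{n-1}\times[-1,1]\to S^n$ that sends meridians to meridians, is a diffeomorphism outside the poles, and satisfies $\kappa(-x,-s)=-\kappa(x,s)$. We choose it so that $z=(1-s)x$, $s\ge1/2$, is a coordinate system around the north pole. The upper hemisphere is the image of $S^{n-1}\times I$.

Extend the functions $f\circ\kappa$ to $[-1,1]^n\times I$, radially in $x$ and with a cut-off near $x=0$. Add the function $s$ to this family, and take the corresponding $\phi$ as in \eqref{phi}. We choose $\eps$ so small that, in the coordinate $z$, the functions $z\mapsto f(\eps z)$ have $C^r$ norm at most $2$ on $\{|z|\le1/4\}$. Let $\F'$ be given by Proposition \ref{hor}, as in the case of the cube. Let $\gamma_t$ be the isotopy of $S^{n-1}$ given by the inductive hypothesis for the restriction of $\F'$.

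Fix a piecewise polynomial $C^q$ function $\theta:I\to I$ equal to $1$ on $[0,3/4]$ and to $0$ on $[7/8,1]$. On the upper hemisphere put
$$
h_t(x,s)=\bigl(\gamma_{t\theta(s)}(x),\ (1-t)s+t\,\phi(\gamma_1(x),s)\bigr).
$$
For $s\le3/4$ the first component does not depend on $s$, and for $s\ge2/3$ the second does not depend on $x$. Near the pole $h_t$ is the homothety $z\mapsto(1-t+t\eps)z$. Thus $h_t$ is a diffeomorphism of the hemisphere. Near the equator it equals $(\gamma_t(x),(1-t+t\eps)s)$. Since $\gamma_t$ is odd, $h_t$ extends to an odd $C^r$ diffeomorphism of $S^n$.

By Proposition \ref{hor}, applied in the charts of $S^{n-1}$, the function $\phi(\gamma_1(x),s)$ has controlled $C^r$ norm. Hence so has $(t,x)\mapsto h_t(x)$. The same proposition bounds $f\circ h_1$ for $0\le s\le3/4$. For $s\ge3/4$, the function $f\circ h_1$ is the composition of $f(\eps\,\cdot)$ with the map $z\mapsto|z|\,\gamma_{\theta(1-|z|)}(z/|z|)$. This map is the identity near $0$ and has controlled $C^r$ norm. The lower hemisphere is covered by symmetry.

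\subsection{Near-critical values}
We need only the following simple case of the quantitative Sard theorem \cite{yomdin1983}.

\begin{lem}\label{sard}
Let $G:Q\to\R^k$ be a controlled $C^1$ map on a box $Q\subset[-1,1]^p$. For $\eta>0$ let $V_\eta$ be the set of those $v\in[-1,1]^k$ that are of the form $G(z)$ with $\mu(dG(z))\le\eta$. Then $\vol V_\eta\le A\eta$, where $A$ is controlled and independent of $\eta$.
\end{lem}

\begin{proof}
Choose such a point $z=z(v)$ as a controlled function of $v\in V_\eta$. Its complexity is bounded independently of $\eta$. Take a controlled decomposition of $V_\eta$ such that on every open cell $z$ is Nash and the derivatives $\partial_iz_j$ have constant signs. On these cells $dG\circ dz$ is the identity. If $\xi$ is a unit vector with $|dG^*\xi|\le\eta$, then
$$
1=|dz^*\,dG^*\xi|\le\eta\sum_{i,j}|\partial_iz_j| .
$$
A line parallel to the $i$-th axis meets the open cells in a controlled number of intervals. On each of them $z_j$ is monotone with values in $[-1,1]$. By Fubini's theorem the integral of $|\partial_iz_j|$ over the union of the open cells is controlled. Integrating the displayed inequality gives the result.
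\end{proof}

\subsection{Proof of Theorem \ref{reach}}
In the affine case we move $M$ into the interior of $W=I^n$ by a homothety and a translation. In the projective case $W=\RP^n$. In both cases $W\subset\R^\ell$, with $\ell$ depending only on $n$.

Near $M$, let $\pi(x)$ be the point of $M$ nearest to $x$. Let $\Pi(x)$ be the orthogonal projection of $\R^\ell$ onto the orthogonal complement of $T_{\pi(x)}M$ in $T_{\pi(x)}W$, and put
$$
\nu(x)=\eps^{-1}\,\Pi(x)(x-\pi(x)).
$$
These maps are controlled and of class $C^\infty$. If $\eps$ is small, $(\pi,\nu)$ identifies a controlled neighborhood $T$ of $M$ in the interior of $W$ with the bundle of normal vectors of length less than $4$. For $v\in\R^\ell$ with $|v|\le1$, the set
$$
M_v=\{x\in T;\ \nu(x)=\Pi(x)v\}
$$
corresponds to a section of this bundle. Hence it is isotopic to $M$.

Let $\theta:T\to I$ be a piecewise polynomial function of $|\nu|^2$, of class $C^{2(n+1)}$, equal to $1$ for $|\nu|\le2$ and to $0$ for $|\nu|\ge3$. Apply Theorem \ref{repar}, with $r=2$, to the components of $\theta\nu/3$ and of $\theta\Pi$, extended by zero to $W$. With the resulting diffeomorphism $h$ put
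$$
H_w(u)=(\theta\nu)(h(u))-(\theta\Pi)(h(u))\,w,\qquad G(u,w)=H_w(u)+w,
$$
for $u\in W$ and $w\in[-1,1]^\ell$. The norms $\|H_w\|_2$ are bounded by a controlled number $A$, and $G$ is a controlled map. Apply Lemma \ref{sard} to $G$, using the $n+1$ standard charts $[-1,1]^n$ in the projective case. We obtain $\eta>0$, with $\eta^{-1}$ controlled, and $v$ with $|v|\le1$, such that $\mu(dG)>\eta$ at every point of $G^{-1}(v)$.

Let $M'=h^{-1}(M_v)$, let $u\in M'$, and put $P=\Pi(h(u))$. Then $H_v(u)=0$ and $G(u,v)=v$. Near $u$ we have $\theta\circ h=1$ and $(\Pi\circ h)H_v=H_v$. Differentiating this identity at $u$ shows that $dH_v(u)$ takes values in $\im P$. The derivative of $G$ in $w$ at $(u,v)$ is $\mathrm{id}-P$, whose adjoint vanishes on $\im P$. Therefore
\begin{equation}\label{trans}
|dH_v(u)^*\xi|>\eta\qquad\text{for all }u\in M'\text{ and all unit vectors }\xi\in\im P .
\end{equation}

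We now replace $h$ by a $C^\infty$ diffeomorphism that is $C^2$-close to it and isotopic to the identity. For the cube we take a Bernstein polynomial of $h$ of large degree, which is again triangular. Since $M_v$ is compact, \eqref{trans} is preserved, and $\|H_v\|_2\le2A$. Then $M'$ is a $C^\infty$ submanifold isotopic to $M$.

By \eqref{trans}, the rank of $dH_v(u)$ is the codimension of $M'$ in $W$. Its kernel contains $T_uM'$, and so equals $T_uM'$. Using \eqref{trans} again, we get
\begin{equation}\label{lower}
\eta\,\dist(a,T_uM')=O\bigl(|dH_v(u)a|\bigr),\qquad a\in T_uW .
\end{equation}
Extend $H_v$ to $\R^\ell$ with $C^2$ norm $O(A)$. Let $u,u'\in M'$ and let $a$ be the orthogonal projection of $u'-u$ to $T_uW$. Then $|u'-u-a|=O(|u'-u|^2)$. As $H_v(u)=H_v(u')=0$, Taylor's formula gives $|dH_v(u)a|=O(A|u'-u|^2)$. Together with \eqref{lower} this yields
\begin{equation}\label{federer}
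\dist(u'-u,T_uM')\le\frac{|u'-u|^2}{2\tau}\qquad\text{for all }u,u'\in M',
\end{equation}
where $\tau^{-1}=O(1+A/\eta)$ is controlled. By Theorem 4.18 of \cite{federer}, condition \eqref{federer} is equivalent to the reach of $M'$ being at least $\tau$. In the affine case a final homothety, of ratio depending only on $n$, takes $I^n$ into the unit ball.

\subsection{Proof of Theorem \ref{metric}}
Let $M'\subset\R^\ell$ be the submanifold given by Theorem \ref{reach}, and let $\tau=D^{-c}$. By \eqref{federer} the geodesics of $M'$, as curves in $\R^\ell$, have curvature at most $1/\tau$. By the Gauss equation the sectional curvatures lie in $[-2\tau^{-2},\tau^{-2}]$. Along a geodesic of length at most $\tau$ the tangent vector makes an acute angle with its initial value, so such a geodesic is not closed. By Klingenberg's lemma the injectivity radius is at least $\tau/2$.

The normal exponential map of $M'$ is injective on the vectors of length at most $\tau/2$, and its Jacobian there is at least $2^{-\dim M}$. Its image lies in a ball of bounded radius. Hence $\vol M'=O(\tau^{\dim M-\ell})$. After multiplying lengths by $2/\tau$ we obtain the required metric, of volume $O(\tau^{-\ell})$.

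\subsection{Proof of Theorem \ref{condition}}
We may suppose that $M$ lies in the interior of $I^n$. After multiplying $f$ by a large constant, the set $\{x\in I^n;\ |f(x)|\le2\}$ also lies in the interior, and $f$ is a submersion at each of its points. Put $F=f/\sqrt{1+|f|^2}$. For $|v|\le1/2$ the sets $F^{-1}(v)\cap I^n$ are isotopic to $M$, and $|F-v|>1/4$ on $\partial I^n$.

Let $h$ be the triangular map given by Theorem \ref{repar} for the components of $F$, with $r=2$. Apply Lemma \ref{sard} to
$$
G(u,w)=F(h(u))+\eta w,\qquad w\in[-1,1]^k,
$$
whose complexity does not depend on $\eta$. We obtain $\eta\le1/4$, with $\eta^{-1}$ controlled, and $v\notin V_{2\eta}$ with $|v|\le1/2$. Put $H=F\circ h-v$. If $|H(u)|\le\eta$, then $v=G(u,w)$ for some $w$, and so
$$
2\eta<\mu(dG(u,w))\le\mu(dH(u))+\eta .
$$
Consequently
\begin{equation}\label{well}
|H|+\mu(dH)>\eta\ \text{ on }I^n,\qquad|H|>\eta\ \text{ on }\partial I^n .
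\end{equation}
As before we may replace $h$ by a triangular polynomial map close to it. Then $H$ is $C^\infty$, it satisfies \eqref{well}, the norm $\|H\|_2$ is bounded by a controlled number $A$, and $H^{-1}(0)$ is isotopic to $M$.

Let $g$ be any $C^\infty$ map such that
\begin{equation}\label{close}
|g-H|+\|dg-dH\|\le\eta/2\quad\text{on }I^n .
\end{equation}
All the maps $(1-t)H+tg$, $t\in I$, satisfy \eqref{well} with $\eta/2$ in place of $\eta$. Hence $g^{-1}(0)\cap I^n$ lies in the interior and is isotopic to $M$. The Bernstein polynomial of $H$ of degree $N$ in each variable is at $C^1$ distance $O(A/\sqrt N)$ from $H$. So it satisfies \eqref{close} for a controlled $N$. It is bounded by $3/2$ on $I^n$, and it remains to divide it by $2$.

\subsection{Proof of Theorem \ref{random}}
We apply the barrier method of \cite{NS}, \cite{GW} to the function $H$ of \eqref{well}. Extend $H$ to a $C^2$ function on $\R^n$, supported in $[-1,2]^n$, with $C^2$ norm $O(A)$. For an integer $L\ge1$ put
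$$
b(x)=(2\pi)^{-n/2}\int_{\R^n} e^{-|x-y|^2/2}\,H(y/L)\,dy .
$$
This function belongs to the Cameron--Martin space of $\Phi$, and its norm there satisfies $\|b\|^2=O(A^2L^n)$. The function $b(L\,\cdot)$ is the convolution of $H$ with a Gaussian of width $1/L$, so its $C^1$ distance from $H$ is $O(A/L)$. Choose a controlled $L$ such that $b(L\,\cdot)$ satisfies \eqref{close} with $\eta/4$ in place of $\eta/2$.

By stationarity, the expected $C^1$ norm of $\Phi(L\,\cdot)$ on $I^n$ is $O(L^{n+1})$. Hence, for some controlled $t$, the symmetric set
$$
K=\bigl\{\varphi;\ |\varphi(L\,\cdot)|+\|d(\varphi(L\,\cdot))\|\le t\eta/4\ \text{ on }I^n\bigr\}
$$
has probability at least $1/2$. By the Cameron--Martin formula and the symmetry of $K$,
$$
\mathbb P(\Phi\in tb+K)\ge e^{-t^2\|b\|^2/2}\,\mathbb P(\Phi\in K)\ge\exp(-D^c).
$$
On this event $g=t^{-1}\Phi(L\,\cdot)$ satisfies \eqref{close}. Therefore the zero set of $\Phi$ in $[0,L]^n$ is isotopic to $M$.

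\end{document}
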